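# The kinetic wave equation for a nonlinear Wigner matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a cubic Schrödinger equation on $\mathbb C^{2N+1}$ whose linear part is a Hermitian Wigner matrix. In a range of power-law scalings, we prove that the wave spectrum follows the kinetic wave equation for any fixed number of kinetic times, whatever the distribution of the entries. The proof replaces diagrammatic expansions by a stability estimate for the flow, obtained by integration by parts on the unitary group and transferred to Wigner matrices by moment comparison.

## 1. Introduction

### 1.1. Kinetic limits and universality

Wave turbulence predicts that the spectrum of a large, weakly nonlinear wave system obeys a kinetic equation. For the Schrödinger equation on a torus, the results [4, 7, 16] were followed by Deng and Hani's derivation on the kinetic timescale [9] and on longer intervals [10].

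Dubach, Germain and Harrop-Griffiths [11] replaced the Laplacian by a matrix from the Gaussian Unitary Ensemble (GUE). They justified the first-order kinetic correction up to time $N^{-\epsilon}T_{\rm kin}^{2/3}$. They also predicted that the description persists up to $T_{\rm kin}$, and that it extends to Wigner matrices. Their argument uses the Haar distribution of the eigenvectors, which Wigner matrices lack. A numerical study of such models appears in [12].

Universality of dynamics driven by a random matrix is known in other settings on bounded time intervals [1, 8]. Here the time is a power of $N$, and the elementary bound on the amplification of perturbations is $\exp(T_{\rm kin}^{1/2})$. Thus even the effect of changing one matrix entry is not controlled a priori.

### 1.2. The model

Let $d=2N+1$ and let $\odot$ denote the entrywise product. We consider
$$i\dot u=Hu+\mu^2\,u\odot\bar u\odot u,\qquad \mu=N^\beta .\tag{1.1}$$
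Solutions are global because the Euclidean norm is conserved.

We call a Hermitian matrix $H$ a *Wigner matrix* if the variables $X_{jk}=\sqrt d\,H_{jk}$, $j\le k$, are independent and centered, with $\mathbb E|X_{jk}|^2=1$, with $\mathbb EX_{jk}^2=0$ for $j<k$, and with moments of every order bounded uniformly in $j,k,N$. Their laws may be discrete and need not be equal. We say that $H$ *matches to order $q$* if the joint moments of order at most $q$ of the real and imaginary parts of each entry are those of the GUE. Every Wigner matrix matches to order $2$.

Write $H=\Psi\Lambda\Psi^*$ with $\Lambda=\operatorname{diag}(\lambda_k)$, and put $a=\sqrt N\Psi^*u$. Fix a Schwartz function $A$ and take
$$u(0)=N^{-1/2}A(H)g,\tag{1.2}$$
where $g$ is a standard complex Gaussian vector independent of $H$. Given $H$, the amplitudes $a_k(0)$ are independent Gaussians of variance $|A(\lambda_k)|^2$.

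### 1.3. The kinetic equation and its timescale

Set
$$\varepsilon=\mu^2/N,\qquad T=T_{\rm kin}=\varepsilon^{-2}=N^{2-4\beta},$$
and let $\varrho(\omega)=\frac1{2\pi}(4-\omega^2)_+^{1/2}$. With $n_i=n(\tau,\omega_i)$, the kinetic wave equation for $n(\tau,\omega)$ is
$$\partial_\tau n=4\pi\int\delta(\omega-\omega_1+\omega_2-\omega_3)\big[n_1n_2n_3-nn_2n_3+nn_1n_3-nn_1n_2\big]\prod_{i=1}^3\varrho(\omega_i)\,d\omega_i,\tag{1.3}$$
with $n(0)=|A|^2$. This is the equation of [11], written in terms of the energy instead of the mode index.

### 1.4. The main result

Let $\vartheta_2=\frac19$, and let $\vartheta_q=\min\{\frac13,\frac{q-2}{2q+3}\}$ for $q\ge3$.

**Theorem 1.1.** *Let $H$ be a Wigner matrix matching to order $q\geq2$, and let $\frac12-\frac14\vartheta_q<\beta<\frac12$. Fix $\tau_*>0$ and a real Schwartz function $\varphi$. There is $c>0$ such that, for large $N$, the solution of (1.1)–(1.2) satisfies*
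$$\mathbb E\sup_{0\le t\le\tau_*T_{\rm kin}}\Big|\frac1d\sum_k\varphi(\lambda_k)|a_k(t)|^2-\int\varphi(\omega)\,n\big(\tfrac t{T_{\rm kin}},\omega\big)\varrho(\omega)\,d\omega\Big|\le N^{-c}.$$
*In particular, this holds for every Wigner matrix when $\frac{17}{36}<\beta<\frac12$.*

In this range of $\beta$, the theorem confirms both predictions of [11], with no restriction on $\tau_*$. It falls short of the full conjecture, which concerns all $\frac14<\beta<\frac12$: even with nine matching moments we reach only $\beta>\frac5{12}$. We do not treat real symmetric matrices. The formulation also differs from [11], where the initial amplitudes have deterministic moduli and the mean spectrum is compared in $\ell^1$. We use Gaussian data and test the random spectrum against smooth functions.

The proof has three parts. First, for Haar eigenvectors, *every* slowly modulated free wave is close to a Gaussian field, even a wave chosen with knowledge of the eigenvectors. Second, this turns one integration by parts on the unitary group into an explicit formula. For the GUE the formula yields both the kinetic equation and the bound $N^\delta$ on the linearized flow. Third, we encode these conclusions in one smooth function of $H$ and compare its expectations under different ensembles.

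Several tools are borrowed. Integration by parts on the unitary group underlies the Schwinger–Dyson equations of [6]. We use the $V^2$ spaces of dispersive theory [13] and the dyadic argument of Christ and Kiselev [5]. Black, Drogin and Hernández [3] used square-root cancellation in time to control linear random propagators. Our comparison follows the moment-matching method [18], with the interpolation of Knowles and Yin [14].

Section 2 states the main estimates and deduces the theorem. Section 3 contains the random matrix estimates, and Section 4 the a priori bounds. Section 5 derives the kinetic equation, Section 6 bounds the linearized flow, and Section 7 carries out the comparison.

### 1.5. Properties of the kinetic equation

With $f=n\varrho$ and $\check f(\omega)=f(-\omega)$, equation (1.3) reads
$$\partial_\tau n=4\pi\big[f*\check f*f-n\,(2\varrho*\check f*f-f*\check\varrho*f)\big].$$
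Since $\varrho'\in L^1$, the right side is locally Lipschitz on $C_b^1(\mathbb R)$. The gain–loss form preserves nonnegativity, and symmetrization shows that $\int f$ is conserved. Young's inequality then gives a linear Gronwall inequality for $\|n\|_\infty$, and afterwards one for $\|\partial_\omega n\|_\infty$. Hence the solution is global and is bounded in $C^1$ on $[0,\tau_*]$.

Define
$$m(r)=\int e^{-i\omega r}\varrho\,d\omega,\qquad c_\tau(r)=\int e^{-i\omega r}n(\tau,\omega)\varrho\,d\omega.$$
Then $|m(r)|\lesssim\langle r\rangle^{-3/2}$ and $|c_\tau(r)|\lesssim\langle r\rangle^{-1}$. By Fourier inversion, (1.3) is
$$\partial_\tau n=S-2n\operatorname{Re}\Sigma,\tag{1.4}$$
where
$$S=4\operatorname{Re}\int_0^\infty e^{i\omega r}|c_\tau|^2c_\tau\,dr,\qquad \Sigma=\int_0^\infty e^{i\omega r}\big(4m|c_\tau|^2-2\bar mc_\tau^2\big)\,dr.$$
The function $\Sigma(\tau,\omega)$ is bounded, and Lipschitz in $\omega$.

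## 2. The main estimates and proof of Theorem 1.1

### 2.1. Notation

We write $\|x\|$ for the Euclidean norm on $\mathbb C^d$, and set
$$(x,y)=\frac1d\sum_j\bar x_jy_j,\qquad |x|=(x,x)^{1/2},\qquad x\cdot y=\operatorname{Re}(x,y).$$
Transposes and traces of real-linear operators refer to the real structure. Let $U(t)=e^{-itH}$, $t_*=\tau_*T$, $\ell=\log N$ and $L=N^\delta$, where $\delta>0$ is small in terms of $\beta$.

The notation $X\lessapprox Y$ means $X\le L^CY$ for large $N$, with $C$ independent of $\delta$. A quantity is *negligible* if it is smaller than every negative power of $N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

### 2.2. Wick ordering and linearization

Define
$$B(x,y,z)=\tfrac13(\bar x\odot y\odot z+x\odot\bar y\odot z+x\odot y\odot\bar z)-\tfrac{2d}{3(d+1)}\big[(x\cdot y)z+(y\cdot z)x+(z\cdot x)y\big].$$
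We call the last part the mean-field part. After multiplication by a time-dependent phase, $v=\sqrt Nu$ solves
$$i\dot v=Hv+\varepsilon B(v,v,v),\qquad v(0)=A(H)g.\tag{2.1}$$
The form $Q(w,x,y,z)=w\cdot B(x,y,z)$ is symmetric. It equals $\frac1{6d}$ times the sum, over the six choices of two conjugated arguments, of
$$\gamma(w,x;y,z)=\sum_j\bar w_j\bar x_jy_jz_j-\frac{d^2}{d+1}\big[(w,y)(x,z)+(w,z)(x,y)\big].$$
Contracting a conjugated argument of $\gamma$ with an unconjugated one gives zero.

From now on $u$ denotes a solution of the linearized equation
$$i\dot u=Hu+3\varepsilon B(v,v,u)+f.\tag{2.2}$$
Let $J(t,s)$ be its real-linear propagator when $f=0$. Since $Q$ is symmetric, $J$ is symplectic:
$$J^{-\top}=iJi^{-1},\qquad\|J^{-1}\|=\|J\|.\tag{2.3}$$
Let $\mathsf K_j:\mathbb C^d\to L^2[0,t_*]$ map $y$ to the $j$th entry of $J(\cdot,0)y$. Finally, put
$$O(t)=(v(t),\varphi(H)v(t))-\int\varphi\,n(t/T)\,\varrho\,d\omega.$$

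### 2.3. The main estimates

**Proposition 2.1 (The Gaussian ensemble).** *Let $H$ be a GUE matrix and $\frac5{12}<\beta<\frac12$. For every sufficiently small $\delta$, w.o.p., for all $t\le t_*$ and all $j$,*
$$\|J(t,0)\|+\|v(t)\|_\infty+\|\mathsf K_j\|\lessapprox1,\qquad |O(t)|\lessapprox T^{-1/4}.$$

Let $\mathcal T$ be the family of operators and scalars
$$H,\quad J(t,0),\quad \mathsf K_j,\quad v_j(t),\quad (U(s)g)_j,\quad L^2O(t).$$
Here $t\in[0,t_*]$ and $s\in[-L,L]$ range over multiples of $N^{-10}$, and scalars are regarded as operators on $\mathbb R$. Fix an integer $p\ge20/\delta$ and a smooth $\zeta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$\Theta=\sum_{\mathsf T\in\mathcal T}\operatorname{tr}(\mathsf T^\top\mathsf T)^p,\qquad F(H,g)=\zeta(L^{-2p}\Theta).$$
If $\Theta\le2L^{2p}$, every member of $\mathcal T$ has norm at most $2L$. The equations then extend these bounds from the grid to all times, with $3L$ in place of $2L$.

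**Proposition 2.2 (Comparison).** *Under the hypotheses of Theorem 1.1, and for $\delta$ sufficiently small, there is $c>0$ such that $|\mathbb EF-\mathbb E_{\rm GUE}F|\le N^{-c}$.*

### 2.4. Proof of Theorem 1.1

Apply Proposition 2.1 with a much smaller value of $\delta$. For the GUE, w.o.p., all members of $\mathcal T$ have norm at most $L^{1/2}$, so $\Theta\le N^{15}L^p\le L^{2p}$. Thus $\mathbb E_{\rm GUE}F$ is negligible.

By Proposition 2.2, the Wigner matrix satisfies $\Theta\le2L^{2p}$ with probability at least $1-2N^{-c}$. On this event $\sup_t|O(t)|\le3/L$. On its complement we use $|O(t)|\le C(1+|g|^2)$, which follows from conservation of mass, and the Cauchy–Schwarz inequality. ∎

## 3. Random matrix estimates

In Sections 3–6, $H$ is a GUE matrix and $\frac5{12}<\beta<\frac12$. Thus $T\le N^{1/3-\kappa}$ for some $\kappa>0$.

### 3.1. Standard facts

By the local semicircle law [2], w.o.p. $\|\Lambda\|\le3$ and the empirical distribution function of the eigenvalues is uniformly within $N^{-1/2}$ of the semicircle distribution function. We condition on such a $\Lambda$. An interval of length $w\ge1/t_*$ then contains at most $CNw$ eigenvalues, and
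$$\Big|\frac1d\sum_k\psi(\lambda_k)-\int\psi\varrho\Big|\lesssim\frac{\|\psi'\|_\infty}{\sqrt N},\qquad\frac1d\sum_k\Big|\int_0^{t_*}\theta(t)e^{-it\lambda_k}dt\Big|^2\lesssim\|\theta\|_{L^2}^2.\tag{3.1}$$
The second bound follows from Sobolev's inequality on intervals of length $1/t_*$ and Plancherel's theorem.

The remaining randomness is the Haar matrix $\Psi$ and the independent Gaussian vector $\mathsf g=\Psi^*g$. Haar measure on $\mathbb U(n)$ satisfies a logarithmic Sobolev inequality with constant $C/n$ in the Hilbert–Schmidt metric [17]. Hence $1$-Lipschitz functions are sub-Gaussian with variance $C/n$. For the metric
$$\sqrt d\,\|\Psi-\Psi'\|_{HS}+\|\mathsf g-\mathsf g'\|,\tag{3.2}$$
we therefore have Gaussian concentration and the Poincaré inequalities $\|f-\mathbb Ef\|_{L^k}\le C_k\|\nabla f\|_{L^k}$, with constants independent of $N$.

### 3.2. Every modulated wave is nearly Gaussian

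For a path $x:[0,t_*]\to\mathbb C^d$, put $\tilde x(t)=U(-t)x(t)$ and
$$[x]=\sup_t|x(t)|+\sup_{t_0<t_1<\cdots}\Big(\sum_i|\tilde x(t_{i+1})-\tilde x(t_i)|^2\Big)^{1/2},$$
$$\|x\|_{L^2}^2=\int|x(t)|^2dt,\qquad \|x\|_{\rm fr}=\sup_{\|\theta\|_{L^2}\le1}\Big|\int\theta(t)x(t)\,dt\Big|.$$
Paths on a subinterval are extended by zero, which changes $[x]$ by a bounded factor. A path is *regular* if $[x]\lessapprox1$. It is *flat* if, in addition, $\sup_t\|x(t)\|_\infty+\|x\|_{\rm fr}\lessapprox1$. We will use
$$\int|(w,x(t))|^2dt\le|w|^2\|x\|^2_{\rm fr},\qquad\|Zx\|_{L^2}\le\|Z\|_{HS}\|x\|_{\rm fr}.\tag{3.3}$$

A family of eight paths $x'^i$ is a *Wick field* if the following two conditions hold.

- All entries are bounded by $\ell$.
- For all $t,s$, the average over $j$ of each monomial of degree at most $6$ in the $x'^i_j(t)$, $x'^i_j(s)$ and their conjugates is within $N^{-1/3}$ of its Gaussian value. This is the value given by Wick's rule for circular complex Gaussians whose covariances are the overlaps $(\cdot,\cdot)$ of these same vectors.

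The mean-field part of $B$ removes the self-contractions. So in a Wick field, $Q$ at a single time and all overlaps $(B(x'^1,x'^2,x'^3)(t),x'^4(s))$ are $O(\ell^CN^{-1/3})$.

**Proposition 3.1.** *There is a set $\mathcal U$ of unitary matrices, of overwhelming probability, with the following property. If $\Psi\in\mathcal U$ and $[x^i]\le1$ for $i=1,\dots,8$, there is a Wick field with $\|x^i-x'^i\|_{L^2}\le\ell^C$.*

*Proof.* Put $\xi=\Psi^*x$, and regard the eight paths as one function on eight copies of $[0,t_*]$.

**Step 1: wave packets.** Divide $[0,t_*]$ dyadically, down to a length in $(\frac12,1]$. Freezing $e^{it\Lambda}\xi$ on the smallest intervals changes $\xi$ by $O(1)$ in $L^2$. The frozen path is a sum, over $O(\ell)$ lengths $l$, of
$$\sum_{|I|=l}1_I(t)e^{-it\Lambda}\delta_I,\qquad\sum_I|\delta_I|^2\le1.$$
For $\omega\in l^{-1}\mathbb Z$, let $E_\omega$ be the span of the modes with $\lambda_k-\omega\in[-\frac1{2l},\frac1{2l})$. Its dimension is at most $CN/l$. On $E_\omega$, expand $e^{-i(t-t_I)(\Lambda-\omega)}$ to order $\ell$, where $t_I$ is the left endpoint of $I$. Up to a negligible error, we may replace $\xi$ by a sum of $O(\ell^2)$ families
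$$\sum_{I,\omega}\phi_{I,\omega}(t)u_{I,\omega},\qquad \phi_{I,\omega}=1_Ie^{-i\omega t}\Big(\frac{t-t_I}l\Big)^{k},\quad u_{I,\omega}\in E_\omega,\quad\sum_{I,\omega}|u_{I,\omega}|^2\le1.$$
Within a family, Bessel's inequality gives $\sum|\int\theta\phi_{I,\omega}|^2\le2\pi l\|\theta\|_{L^2}^2$. There are $n_0\le CT\ell^2$ functions $\phi$ in all.

**Step 2: subspaces of small entropy.** Let $\sigma_j=2^{1-j}\sqrt{t_*}$, and stop at the first $j_*$ with $\sigma_{j_*}\le T^{-1/2}$. For each family and each $\omega$, take the singular value decomposition of the matrix with columns $(u_{I,\omega})_I$. Round its left singular vectors to a fixed $N^{-10}$-net in $E_\omega$. Let $\mathcal K_j$ be the span of the rounded vectors whose singular value $s$ satisfies $ls^2\ge\sigma_j^2$. Let $\Pi_j$ be the projection onto $\mathcal K_j$.

These spaces increase, $\mathcal K_0=0$, and their dimension is at most $n_0$. Each family contributes at most $l/\sigma_j^2$ vectors, each taken from a net of logarithmic size at most $CN\ell/l$. Hence the vectors defining $\mathcal K_1,\dots,\mathcal K_j$ can be chosen in at most $\exp(CN\ell^3\sigma_j^{-2})$ ways. Bessel's inequality and the orthogonality of the $E_\omega$ give
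$$\|(1-\Pi_j)\xi\|_{\rm fr}\le C\ell^2\sigma_j.\tag{3.4}$$
Since $\xi$ has rank at most $n_0$, it follows that $\|(1-\Pi_{j_*})\xi\|_{L^2}\le\ell^C$.

Choose by Gram–Schmidt an orthonormal basis $(b_i)$ adapted to the spaces $\mathcal K_j$. Expand $\Pi_{j_*}\xi$ in the functions $\phi\, b_i$ and round the coefficients to precision $N^{-10}$. The resulting path $\xi'$ satisfies (3.4) and $|\xi'(t)|\le C$. The array of coefficients, together with the dimensions of the $\mathcal K_j$, takes at most $\exp(CT^2\ell^5)\le\exp(N/T)$ values.

**Step 3: concentration.** Fix these discrete data. Let $\mathcal D(\Psi)$ be the $L^2$ distance from $\Psi\xi'$ to the set of Wick fields, and let $\mathcal D_j$ be its conditional expectation given $\Psi|_{\mathcal K_j}$. The remaining vectors $\Psi b_i$ form a uniform frame in the orthogonal complement. Therefore $\mathcal D_j$ depends only on the array and on the vectors chosen up to stage $j$.

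Given $\Psi|_{\mathcal K_{j-1}}$, the rest of $\Psi$ is a Haar isometry in dimension at least $d/2$. By (3.3) and (3.4), $\mathcal D$ is a $C\ell^2\sigma_j$-Lipschitz function of this isometry. By Jensen's inequality, $\mathcal D_j-\mathcal D_{j-1}$ is then sub-Gaussian with variance $C\ell^4\sigma_j^2/N$. A union bound shows that, w.o.p., $|\mathcal D_j-\mathcal D_{j-1}|\le\ell^4$ for all $j$ and all choices of the data. This defines $\mathcal U$.

**Step 4: the mean.** It remains to bound $\mathcal D_0=\mathbb E\mathcal D$. The frame $(\Psi b_i)$ has the law of the polar factor of a matrix $G$ with at most $n_0$ columns and independent complex Gaussian entries of variance $1/d$. The two differ by $O(\sqrt{n_0/d})$ in expected operator norm. Replacing the frame by $G$ thus changes the field by $O(\sqrt{n_0T/d})=o(1)$ in expected $L^2$ norm.

The new field has independent, identically distributed Gaussian rows of bounded variance. Moment bounds for independent sums, and a union bound over a fine time grid, show that it is a Wick field w.o.p. Since zero is a Wick field, we also always have $\mathcal D\le C\sqrt T$. Hence $\mathcal D_0\le C$. ∎

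Define $\|x\|_{\rm St}=\sup_t\|x(t)\|+(\int\sum_j|x_j|^3dt)^{1/3}$.

**Lemma 3.2.** *Let $\Psi\in\mathcal U$.*

*(a) If $[x^i]\le1$ and the entries of $x^1,x^2$ are bounded by $M\ge1$, then for every interval $I$,*
$$\Big|\int_IQ(x^1,x^2,x^3,x^4)\,dt\Big|\le M^2\ell^C|I|^{1/2}.$$

*(b) We have $\|x\|_{\rm St}+\max_j\|x_j\|_{L^2}\le\ell^C\sqrt d\,[x]$.*

*(c) Let $x^1$ be flat and $x^2,x^3$ regular, and write $\hat x=B(x^1,x^2,x^3)$ and $\hat x'=B(x'^1,x'^2,x'^3)$. Then $\|\hat x'\|_{\rm fr}\lessapprox1$. If $x^2$ is also flat, then $\|\hat x-\hat x'\|_{L^2}+\|\hat x\|_{\rm fr}\lessapprox1$.*

*Proof.* Let $z=x-x'$. For (a), the case $|I|\le1$ is immediate. Otherwise, use
$$|Q(x)-Q(x')|\le M^2\ell^C(|z|+|z|^2),\qquad |Q(x')|\le\ell^CN^{-1/3}.$$
For (b), use $|x'_j|\le\ell$, $\|z\|_\infty\le2\sqrt d$ and $T\le\sqrt d$.

For (c), note that $\|x'^1\|_{\rm fr}\le\|x^1\|_{\rm fr}+\|z\|_{L^2}$. By Wick's rule, $|\int\theta\hat x'|^2$ is the variance of a cubic Gaussian chaos, up to an error $\lessapprox TN^{-1/3}\|\theta\|^2_{L^2}$. This variance is bounded by a sum of quadratic forms in $\theta$. Their kernels are products of the three positive kernels $(x'^i(t),x'^i(s))$ or their conjugates. The first kernel has operator norm $\lessapprox1$, and the other two are bounded. Schur's product inequality gives the first claim. If $x^2$ is flat, then $|\hat x-\hat x'|\lessapprox|z|$, which gives the second. ∎

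### 3.3. Integration by parts

Let $Y$ be $i$ times an independent GUE matrix. Put
$$Q_Y'(y^1,\dots,y^4)=\sum_iQ(y^1,\dots,Yy^i,\dots,y^4),$$
and define $B'_Y$ by $w\cdot B_Y'(x,y,z)=Q'_Y(w,x,y,z)$.

For a tensor $\xi(\Psi)$, let $\partial\xi$ be the derivative at $\theta=0$ of $e^{-\theta Y}\xi(e^{\theta Y}\Psi)$, where $e^{-\theta Y}$ acts on every factor and $\Lambda,\mathsf g$ are fixed. Thus $\partial H=0$ and $\partial v(0)=0$. Let $Y_1$ denote the action of $Y$ on the first factor.

**Lemma 3.3.** *For a Lipschitz function $\xi$ with values in real $4$-tensors,*
$$(1+d^{-1})\,\mathbb EQ(\xi)=\mathbb E\,Q(Y_1\partial\xi).$$

*Proof.* Invariance of Haar measure gives $\mathbb E[Q_Y'(Y_1\xi)+Q(Y_1\partial\xi)]=0$. We have $\mathbb E_YY^2=-1$ and, for complex tensor products,
$$\mathbb E_Y[Yx\otimes Yy]=-d^{-1}y\otimes x,\qquad\mathbb E_Y[Yx\otimes\overline{Yy}]=(y,x)\,\mathrm{Id}.$$
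In each term $\gamma$, one argument has the same conjugation as the first, and contributes $-d^{-1}\gamma$. The other two contribute contractions, which vanish. Hence $\mathbb E_YQ'_Y(Y_1\xi)=-(1+d^{-1})Q(\xi)$. ∎

For two quadruples of vectors, define
$$\mathsf G(x;y)=d\,\mathbb E_Y\big[Q(Yx^1,x^2,x^3,x^4)\,Q_Y'(y)\big].$$
Let $\hat x=B(x^2,x^3,x^4)$, and let $\hat y^i$ be $B$ applied to the three vectors other than $y^i$. The covariance of $Y$ gives
$$\mathsf G(x;y)=\tfrac12\operatorname{Re}\sum_i\big[(y^i,x^1)(\hat x,\hat y^i)-(\hat x,y^i)(\hat y^i,x^1)\big].\tag{3.5}$$
Replacing $(\hat x,\hat y^i)$ by its Wick value and dropping the second term, we obtain
$$\mathsf G_0(x;y)=\frac1{36}\sum_{\pi\in S_4}\ \sum_{\substack{P\subset\{1,2,3,4\}\\|P|=2}}\ \prod_{j\in P}(y^{\pi j},x^j)\prod_{j\notin P}(x^j,y^{\pi j}).\tag{3.6}$$
If two of the paths $y^i(s)$ have frame norm $\lessapprox 1$, then (3.3) bounds the $L^1(ds)$ norm of each product in (3.6):
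$$\int|\text{product}|\,ds\lessapprox\prod_j|x^j|\ \sup_s|y'(s)|\ \sup_s|y''(s)|.\tag{3.7}$$
Here $y',y''$ are the other two paths. The same bound holds with $x$ and $y$ exchanged.

**Lemma 3.4.** *Let $\Psi\in\mathcal U$, let the paths $x^i,y^i$ be regular, and let $x^1$ be flat. Assume one of the following.*

*(I) At most one $x^i$ and at most one $y^i$ fail to be flat.*

*(II) At most two $x^i$ fail to be flat, and all $y^i$ are flat.*

*Then*
$$\varepsilon^2\iint\big|\mathsf G(x(t);y(s))-\mathsf G_0(x(t);y(s))\big|\,dt\,ds\lessapprox\varepsilon.$$

*Proof.* Apply Proposition 3.1 to the eight paths. Lemma 3.2(c) applies in full to each $\hat y^i$. We can write $\hat x=\hat x'+z_1+z_2$, where
$$\|\hat x'\|_{\rm fr}+\|z_1\|_{L^2}+\int d^{-1}\|z_2\|_{\ell^1}\,dt\lessapprox1.$$
Here $z_2$ contains the product of the errors in two nonflat paths, so it vanishes in case (I). In case (II), the entries of $y^i$ and $\hat y^i$ are $\lessapprox1$, and
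$$\int\big(|(y^i,x^1)|+|(\hat y^i,x^1)|\big)ds\lessapprox\sqrt T.$$
So $z_2$ contributes $\lessapprox\sqrt T$ to the double integral, and we discard it.

Let $\|\cdot\|_2$ be the norm of $L^2(dt\,ds)$. By (3.3), $\|(w(t),w'(s))\|_2\le\|w\|_{\rm fr}\|w'\|_{L^2}$. The first factors in (3.5) therefore satisfy
$$\|(y^i,x^1)\|_2+\|(\hat x'+z_1,y^i)\|_2\lessapprox\sqrt T.$$
Replacing the second factors by their primed versions changes them by $\lessapprox1$ in this norm. The primed versions differ from their Wick values by $\lessapprox TN^{-1/3}\le1$, and the Wick value of $(\hat y'^i,x'^1)$ is zero. By Cauchy–Schwarz, these replacements cost $\lessapprox\sqrt T$.

Finally, remove the primes from the resulting products, one path at a time. Each side has two flat paths, so (3.7) bounds the cost by $L^C\int|z|\,dt\lessapprox\sqrt T$. Multiplying by $\varepsilon^2$ proves the lemma. ∎

## 4. A priori bounds

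Put $K_0=2\|A\|_\infty+1$, so that $|v(0)|\le K_0$ w.o.p.

**Lemma 4.1.** *Suppose that $\Psi\in\mathcal U$ and $|v(0)|\le K_0$, and that $\|J(t,0)\|\le3L$ and $\|v(t)\|_\infty\le2L^2$ on $[0,t_1]$. Then on this interval, with an absolute constant $C_0$,*
$$|v(t)-U(t-s)v(s)|+\|J(t,s)-U(t-s)\|\le L^{C_0}\varepsilon|t-s|^{1/2}.\tag{4.1}$$
*Moreover, solutions of (2.2) satisfy*
$$[u]\lessapprox|u(0)|+\sup_{[y]\le1}\Big|\int f\cdot y\,dt\Big|.\tag{4.2}$$

*Proof.* Let $|I|\le L^{-12}T$. As long as the norm $[v]_I$ of the restriction to $I$ is at most $2K_0$, apply Lemma 3.2(a) with a free solution as the last argument. This bounds the increments of $\tilde v$ by $L^5\varepsilon|t-s|^{1/2}$. It follows that $[v]_I\le K_0+L^{-1}$, so a continuity argument closes. The same argument applies to solutions of (2.2) with $f=0$. Summing over intervals and using $\|J(t,s)\|\le9L^2$ gives (4.1).

By duality, the square sum of the increments of $J(t,0)^{-1}u(t)$ over a partition $(I_k)$ equals $\int f\cdot y$, with
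$$y=i\sum_k1_{I_k}J(t,0)^{-\top}y_k,\qquad\sum_k|y_k|^2\le1.$$
By (4.1) and (2.3), $[y]\lessapprox1$. Multiplication by $J(t,0)$ then gives (4.2). ∎

Let $e\in\mathbb C^d$ have independent standard normal real and imaginary parts, independent of everything else.

**Lemma 4.2.** *Let $W(t)$ be real-linear and independent of $e$, with $\|W(t)\|\lessapprox1$ and $\|W(t)-W(s)\|\lessapprox\varepsilon|t-s|^{1/2}$. Then*
$$d^{-1}\Big\|\int\theta(t)U(t)W(t)\,dt\Big\|_{HS}^2\lessapprox\|\theta\|^2_{L^2},\tag{4.3}$$
*and $U(t)W(t)e$ is flat w.o.p.*

*Proof.* For constant $W$, (4.3) follows from (3.1). In general, decompose $W$ dyadically as in Proposition 3.1, and apply Cauchy–Schwarz to the sum over intervals at each scale.

The entries of $x=UWe$ are Gaussians of variance $\lessapprox1$. The quantity $\|x\|_{\rm fr}^2$ is the operator norm of the kernel $(x(t),x(s))$. Its mean has operator norm $\lessapprox1$ by (4.3), and its fluctuations are w.o.p. uniformly $\lessapprox d^{-1/2}$. Since $T\le\sqrt d$, the path is flat. ∎

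We now set up the bootstrap. Let $\mathcal G(t_0)$ be the set of $(\Psi,\mathsf g)$ such that $\Psi\in\mathcal U$, $|v(0)|\le K_0$, and, on $[0,t_0]$,
$$\|J(t,0)\|\le L,\qquad\|v(t)\|_\infty\le L^2,\qquad\|v\|_{\rm fr}\le L^{C_1}.$$
The absolute constant $C_1$ is chosen below. Let $t_1=\min\{t_0+N^{-10},t_*\}$. On $\mathcal G(t_0)$, these bounds extend to $[0,t_1]$ with an additional factor $2$.

**Lemma 4.3.** *If $(\Psi',\mathsf g')$ is within distance $L$ of a point of $\mathcal G(t_0)$ in the metric (3.2), then its solution satisfies $\|J'(t,0)\|\le3L$ and $\|v'(t)\|_\infty\lessapprox1$ on $[0,t_1]$.*

*Proof.* Let $v$ be the solution at the nearby point $(\Psi,\mathsf g)$. Write $\Psi'=R\Psi$ and $Z=R-1$, so that $\|Z\|_{HS}\le L/\sqrt d$. Set
$$u=R^*v'-v,\qquad z=v'-v=u+Zv+Zu.$$
Then $\|u(0)\|\lessapprox1$, and $u$ solves (2.2) with $f=\varepsilon(f_1+f_2+f_3)$, where
$$f_1=3B(v,v,Zv)+Z^*B(v,v,v),\qquad f_2=3B(v,v,Zu)+3Z^*B(v,v,z),$$
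$$f_3=R^*\big[3B(v,z,z)+B(z,z,z)\big].$$
Let $\rho=\sqrt d\,[u]$. By (3.3) and Lemma 3.2(b), $\|z\|_{\rm St}\lessapprox1+\rho$.

Test against $y$ with $[y]\le1$. By (3.3) and Lemma 3.2(c), $f_1$ contributes at most
$$L^C\varepsilon\sqrt T\,\|Z\|_{HS}\big(\|v\|_{\rm fr}+\|B(v,v,v)\|_{\rm fr}\big)\lessapprox d^{-1/2}.$$
Since $T\|Z\|\le1$, the term $f_2$ contributes $\lessapprox\varepsilon(1+\rho)d^{-1/2}$. For $f_3$, use Hölder's inequality in the form
$$\int|Q(w,x^1,x^2,x^3)|\,dt\lesssim d^{-1}\sup_t\|w\|_\infty\prod_i\|x^i\|_{\rm St},\tag{4.4}$$
where the mean-field part is covered by $T\le\sqrt d$. This gives $\lessapprox\varepsilon(1+\rho)^3d^{-1/2}$.

Thus (4.2) yields $\rho\lessapprox1+\varepsilon(1+\rho)^3$. By continuity in time, $\rho\lessapprox1$, which bounds $\|v'\|_\infty$.

After conjugation by $R$, the two linearized equations differ by the form
$$3\varepsilon\big[Q(v+z,v+z,Rx,Ry)-Q(v,v,x,y)\big].$$
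By (4.4), its time integral is $\lessapprox\varepsilon[x][y]$. Another application of (4.2) gives $\|R^*J'R-J\|\lessapprox\varepsilon$. ∎

**Bootstrap hypothesis.** Until the end of Section 6.2, assume that $\mathbb P(\mathcal G(t_0))\ge\frac12$, and work on $[0,t_1]$.

Let $\chi$ be a Lipschitz function of the distance to $\mathcal G(t_0)$, equal to $1$ at distance at most $L/2$ and to $0$ at distance at least $L$. By concentration, $\chi=1$ and $\nabla\chi=0$ w.o.p. On the support of $\chi$, the solution, its propagator and their first derivatives are polynomially bounded, by Lemma 4.3.

We insert $\chi$ in all expectations below without displaying it. Terms involving $\nabla\chi$, and events of negligible probability, then make negligible contributions.

**Lemma 4.4.** *W.o.p., $\|J(t,0)\|\le3L$, $\|v(t)\|_\infty\le L^2$ and $\|v\|_{\rm fr}\le L^{C_1}$. For each fixed bounded function $\psi$, w.o.p., uniformly in $s,t$,*
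$$|(v(s),\psi(H)v(t))-\mathbb E(v(s),\psi(H)v(t))|\lessapprox\sqrt{T/d}.\tag{4.5}$$

*Proof.* The first bound is Lemma 4.3. The function $\chi v$ is odd in $\mathsf g$, and $\|\nabla_{\mathsf g}v_j\|\le CL$. The Poincaré inequalities in $\mathsf g$ and a union bound over a time grid give $\|v\|_\infty\le L^2$ w.o.p. Hence (4.1) holds w.o.p.

In the frame rotating with $\Psi$, Duhamel's formula bounds the derivative of $v$ in a unit direction of (3.2) by $L^C\sqrt T$ in Euclidean norm. This gives (4.5).

The Poincaré inequality in $\mathsf g$ and (4.3) give $\mathbb E|\int\theta v|^2\le L^C\|\theta\|_{L^2}^2$, where $C$ depends only on $C_0$. By (4.5), the kernel $(v(s),v(t))$ differs from its mean by $\lessapprox T^{3/2}d^{-1/2}\le N^{-\kappa}$ in operator norm. We may therefore choose $C_1$ depending only on $C_0$. ∎

## 5. The leading order terms

### 5.1. A formula for the response

Put $e(t)=J(t,0)e$ and $\check e(t)=J(t,0)(-ie)$. Both paths are flat w.o.p. We have $d\,\mathbb E_e[(e\cdot w)e]=w$ and, by (2.3), $J(t,0)^{-\top}e=i\check e(t)$. So the solution of (2.2) that vanishes at time $s_0$ is
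$$u(t)=-d\,\mathbb E_e\Big[e(t)\int_{s_0}^t\check e(s)\cdot f(s)\,ds\Big].\tag{5.1}$$
In particular, $\partial v$ is given by (5.1) with $s_0=0$ and $f=\varepsilon B_Y'(v,v,v)$.

Write $r=t-s$. Cyclicity of the real trace gives $\mathbb E_e(\check e(s),\psi(H)e(s))=\frac{2i}d\sum_k\psi(\lambda_k)$. Together with (4.1), this shows that for $|\psi|\le1$,
$$\mathbb E_e(\check e(s),\psi(H)e(t))=\frac{2i}d\sum_k\psi(\lambda_k)e^{-ir\lambda_k}+O(L^C\varepsilon\sqrt r).\tag{5.2}$$

If $w$ is independent of $e$, then $|(\check e(s),w)|\lessapprox d^{-1/2}|w|$ w.o.p. A product in (3.6) containing such a factor will be called *unpaired*. Its contribution to $\varepsilon^2\iint\mathsf G_0$ is $\lessapprox T/\sqrt d\le\varepsilon$.

### 5.2. The two-time spectrum

Let $\tilde a(t)=e^{it\Lambda}\Psi^*v(t)$. For $s\le t$, define
$$\mathfrak n_k(t,s)=\mathbb E\big[\overline{\tilde a_k(s)}\,\tilde a_k(t)\big],\qquad \mathfrak n^0_k(t,s)=n(s/T,\lambda_k)\exp\Big(-\int_{s/T}^{t/T}\Sigma(\tau,\lambda_k)\,d\tau\Big),$$
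$$\eta(t)=\sup_{s'\le s\le t}\frac1d\sum_k|\mathfrak n_k(s,s')-\mathfrak n_k^0(s,s')|,\qquad r_0=T^{1/8}.$$

**Proposition 5.1.** *We have $\eta(t_1)\lessapprox T^{-1/4}$. Moreover, w.o.p.,*
$$|(v(s),v(t))|\le C\langle t-s\rangle^{-1}+C/r_0.\tag{5.3}$$

*Proof.* The quantity $\eta(0)$ is negligible. By continuity, it suffices to work at times when $\eta\le1/r_0$.

The function defining $\mathfrak n_k^0$ is uniformly Lipschitz in $\lambda_k$. Thus (3.1), (4.5) and an integration by parts in $\omega$ give (5.3). They also give
$$|(v(s),v(t))-c_{t/T}(r)|\le\eta(t)+C\varepsilon\qquad(0\le r\le r_0).\tag{5.4}$$

Fix a function $\psi$ with $|\psi|\le1$, write $\psi_k=\psi(\lambda_k)$, and put $y(t)=i\bar\psi(H)U(t-t')v(t')$. For fixed $t'\le t$,
$$\frac d{dt}\operatorname{Re}\frac1d\sum_k\psi_k\mathfrak n_k(t,t')=\varepsilon\,\mathbb EQ(v,v,v,y).$$
For real $\psi$, the derivative of $\frac1d\sum\psi_k\mathfrak n_k(t,t)$ is twice the right side with $t'=t$. We treat the two cases together.

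Set $\mathbf y(s)=(v,v,v,\check e)(s)$ and $e_y(t)=i\bar\psi(H)U(t-t')e(t')$. Lemma 3.3 and (5.1) give, up to a negligible error,
$$\begin{aligned}(1+d^{-1})\,\varepsilon\,\mathbb EQ(v,v,v,y)={}&-\varepsilon^2\,\mathbb E\int_0^t\big[\mathsf G(e,v,v,y;\mathbf y)+2\mathsf G(v,e,v,y;\mathbf y)\big]ds\\&-\varepsilon^2\,\mathbb E\int_0^{t'}\mathsf G(v,v,v,e_y;\mathbf y)\,ds.\end{aligned}\tag{5.5}$$
The first four arguments of $\mathsf G$ are evaluated at time $t$.

Integrate in $t$. By Lemma 3.4(I), we may replace $\mathsf G$ by $\mathsf G_0$ and discard the unpaired products, at a total cost $\lessapprox\varepsilon$. By symmetry, each $\mathsf G_0$ then takes the form
$$\tfrac13\operatorname{Re}\big[o_1(o_2\bar o_3\bar o_4+\bar o_2o_3\bar o_4+\bar o_2\bar o_3o_4)\big].\tag{5.6}$$
Here $o_1$ is the overlap of $\check e(s)$ with $e(t)$ or $e_y(t)$. The other factors are the overlaps of $v(s)$ with the remaining three vectors.

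**Distant times.** Every product has two factors $(v(s),v(t))$ or their conjugates. For $r>r_0$, bound these by (5.3), and apply (3.3) to the other two factors. The total contribution is $\lessapprox r_0^{-2}=T^{-1/4}$.

**Nearby times, first line of (5.5).** For $r\le r_0$, we use (5.2), (5.4) and (4.1) to make the replacements
$$o_1\to2im(r),\qquad o_2,o_3\to c:=c_{t/T}(r),\qquad o_4\to i\mathfrak p,$$
where, after taking the expectation,
$$\bar{\mathfrak p}=\frac1d\sum_k\psi_ke^{ir\lambda_k}\mathfrak n_k(t,t').$$
All factors are bounded by constants independent of $L$, once $o_1$ is averaged in $e$. Since $m$ is integrable, the error per unit time is at most $\varepsilon^2(C\eta(t)+L^C\varepsilon r_0^{3/2})$. By (5.6), the main term is
$$-\varepsilon^2\operatorname{Re}\int_0^{r_0}\bar{\mathfrak p}\,(4m|c|^2-2\bar mc^2)\,dr.$$
Extending the integral to infinity produces $-\varepsilon^2\operatorname{Re}\frac1d\sum\psi_k\Sigma(t/T,\lambda_k)\mathfrak n_k(t,t')$, with error $O(\varepsilon^2r_0^{-2})$. The initial layer $t\le r_0$ contributes only $\lessapprox\varepsilon^2r_0^2$ in total.

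**Nearby times, second line of (5.5).** If $t'$ is fixed, the region $s\le t'\le t$, $r\le r_0$ has area at most $r_0^2$, and contributes $\lessapprox\varepsilon^2r_0^2$.

If $t'=t$, then (5.2) replaces $o_1$ by $-\frac2d\sum\psi_ke^{-ir\lambda_k}$, and $o_2,o_3,o_4$ are replaced by $c$. The main term is $\frac{\varepsilon^2}{2d}\sum\psi_kS(t/T,\lambda_k)$. The errors are as before: by (5.3) and (5.4), replacing the cubic factor costs at most $C(\eta(t)+\varepsilon)\langle r\rangle^{-2}$, which is integrable.

Now take the supremum over $\psi$. In the normalized $\ell^1$ norm, the time-integrated forms of
$$\partial_t\mathfrak n_k(t,t')=-\varepsilon^2\Sigma\,\mathfrak n_k(t,t'),\qquad\partial_t\mathfrak n_k(t,t)=\varepsilon^2\big(S-2\operatorname{Re}\Sigma\;\mathfrak n_k(t,t)\big)$$
hold with error at most $C\varepsilon^2\int_0^t\eta+L^CT^{-1/4}$. By (1.4), $\mathfrak n_k^0$ solves these equations exactly. Hence
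$$\eta(t)\le C\varepsilon^2\int_0^t\eta(s)\,ds+L^CT^{-1/4}.$$
The constant multiplying the integral does not depend on $N$. Gronwall's inequality gives $\eta\lessapprox T^{-1/4}\ll1/r_0$, which closes the continuity argument. ∎

## 6. The linearized operator

Let $\mathcal A(t)=J(t,0)J(t,0)^\top$.

**Proposition 6.1.** *For every positive integer $p$, $\mathbb E\operatorname{tr}\mathcal A(t)^p\le C_pd$ on $[0,t_1]$.*

### 6.1. Reduction to a quartic form

Take $h=L^{-C_2}$, with $C_2$ large and independent of $\delta$ and $p$. Consider an interval $I=[s_0,s_1]$ of length at most $hT$. By (4.1), $P(t)=U(s_0-t)J(t,s_0)$ satisfies $\|P-1\|\le\frac12$ on $I$.

Let $\alpha_k,w_k$ be the eigenvalues and eigenvectors of $\mathcal A=\mathcal A(s_0)$, with $|w_k|=1$. The Lieb–Thirring inequality [15] states that $\operatorname{tr}(XYX)^p\le\operatorname{tr}(X^pY^pX^p)$ for positive matrices. It gives
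$$\operatorname{tr}\mathcal A(s_1)^p\le\sum_k\alpha_k^p\ w_k\cdot(P^\top P)^pw_k,\qquad P=P(s_1).$$
By Taylor's formula and (2.3), for $|w|=1$,
$$w\cdot(P^\top P)^pw\le1+p(|Pw|^2-1)+C_p\big(|(P-1)w|^2+|(P-1)iw|^2\big).$$
The right side, minus one, is a fixed linear combination of $|Pw|^2-1$, of $w\cdot Pw-1$, and of the same expressions for $iw$. By (2.2), each of these is a constant times
$$\varepsilon\int_IQ\big(v,v,iW(t)w,J(t,s_0)w\big)\,dt,\qquad W(t)\in\{U(t-s_0),J(t,s_0)\},$$
with $w$ possibly replaced by $iw$. We will prove
$$\Big|\varepsilon\,\mathbb E\int_I\sum_k\alpha_k^p\,Q\big(v,v,iWw_k,J(t,s_0)w_k\big)\,dt\Big|\le C_ph\,\mathbb E\operatorname{tr}\mathcal A^p+N^{-1}.\tag{6.1}$$
The proof with $iw_k$ is identical. Iterating over at most $\tau_*/h+1$ intervals then proves Proposition 6.1.

### 6.2. Proof of (6.1)

Apply Lemma 3.3, noting that $\sum\alpha_k^pw_k\otimes w_k=\mathcal A^p$ is a smooth function of $\Psi$. We write every resulting term as $\sum_k\alpha_k^p$ times a coefficient, and show that the coefficient, averaged in $e$ and $Y$, is $O(h)$ on the overwhelming event of Sections 4 and 5.

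**(a) The derivative falls on $v$.** By (5.1), the coefficient is a double integral of $\varepsilon^2\mathsf G$. The arguments at time $t$ are $v$, $e$ and two regular paths of norm at most $2$, with $v$ or $e$ first. The arguments at time $s$ are $(v,v,v,\check e)$. This is case (II) of Lemma 3.4.

**(b) The derivative falls on $J(t,s_0)$.** This produces the derivative of a solution of the homogeneous equation (2.2), with its value at $s_0$ fixed.

**(c) The derivative falls on $\mathcal A^p$.** Put $\mathcal K=\partial J(s_0,0)\,J(s_0,0)^{-1}$. Then $\partial\mathcal A^p$ is the sum of the matrices $\mathcal A^j\mathcal K\mathcal A^{p-j}$, $0\le j<p$, and their transposes. Sorting the matrix elements according to the larger eigenvalue gives
$$\mathcal A^j\mathcal K\mathcal A^{p-j}=\sum_k\alpha_k^p\big[(D_k\mathcal Kw_k)\otimes w_k+w_k\otimes(D_k'\mathcal K^\top w_k)\big],$$
where
$$D_k=(\mathcal A/\alpha_k)^j1_{\mathcal A\le\alpha_k},\qquad D'_k=(\mathcal A/\alpha_k)^{p-j}1_{\mathcal A<\alpha_k}$$
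are contractions. Also, $\mathcal K^\top=i\mathcal Ki$ by (2.3).

Consequently, in both (b) and (c), the coefficients have the form
$$\varepsilon\int_I\mathbb E_YQ\big(Yv,v,x^0(t),W'(t)u(t'')\big)\,dt.$$
The path $x^0$ is regular, with $|x^0|\le2$. The function $u$ solves (2.2) on $[s',t'']$, with $u(s')=0$ and
$$f=3\varepsilon B'_Y(v,v,x)+6\varepsilon B(v,\partial v,x).\tag{6.2}$$
Here $x$ is a homogeneous solution with $|x(s_0)|=1$. In (b), $[s',t'']=[s_0,t]$ and $W'\in\{1,i\}$. In (c), $[s',t'']=[0,s_0]$, and $W'(t)$ is $iW(t)$ or $J(t,s_0)$ composed with a fixed contraction. In both cases $W'(t)e(t'')$ is flat by Lemma 4.2.

By (5.1), the first part of (6.2) contributes a double integral of
$$\varepsilon^2\,\mathsf G\big(v,v,x^0,W'e(t'');\,v,v,x,\check e\big),\tag{6.3}$$
which is of type (I).

For the second part, define $\Omega(s)=0$ for $s\le s'$, and for $s\geq s'$ let
$$\Omega(s)y=\varepsilon\int_{s'}^sJ(\sigma,0)^{-1}(-i)B\big(v,J(\sigma,0)y,x\big)\,d\sigma.$$
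By (5.1),
$$\partial v(\sigma)=J(\sigma,0)\int_0^\sigma\mathfrak f(s)\,ds,\qquad\mathfrak f(s)=-\varepsilon d\,\mathbb E_e\big[e\,Q_Y'(v,v,v,\check e)(s)\big].$$
The contribution to $u(t'')$ is therefore
$$6J(t'',0)\int_0^{t''}\big(\Omega(t'')-\Omega(s)\big)\mathfrak f(s)\,ds.$$
In the term containing $\Omega(s)$, transpose this operator onto the other occurrence of $e$. We obtain double integrals of
$$\varepsilon^2\,\mathsf G\big(v,v,x^0,W'J(t'',0)\Omega(t'')e;\,v,v,v,\check e\big),\tag{6.4}$$
$$\varepsilon^2\,\mathsf G\big(v,v,x^0,W'e(t'');\,v,v,v,J(s,0)(-i\Omega(s)^\top e)\big).\tag{6.5}$$
Since $v,e,\check e$ are flat, Lemma 3.2(a) bounds the increments of $\Omega e$ and $\Omega^\top e$ over a time $r$ by $L^C\varepsilon\sqrt r$. Thus the new paths are regular, and in case (b) they have size $\lessapprox\sqrt h$. The terms (6.4) and (6.5) are of types (II) and (I), respectively.

Lemma 3.4 now replaces every $\mathsf G$ by $\mathsf G_0$, at a cost $\lessapprox\varepsilon$. We also discard the unpaired products. It remains to bound three contributions.

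*The terms (6.4) and (6.5) in case (b).* By (3.7), they contribute $\lessapprox\varepsilon^2|I|\sqrt h\le h^{3/2}$.

*All other terms, for $r>r_0$.* Each product contains $(v(s),v(t))$ or its conjugate. Two of its other factors involve flat paths at time $s$. By (5.3) and (3.3), the contribution is $\lessapprox h/r_0$.

*All other terms, for $r\le r_0$.* In case (c), we have $s\le s_0\le t$, so the contribution is $\lessapprox\varepsilon^2r_0^2$. In case (a), and in (6.3) for case (b), the only factor depending on $e$ is $(\check e(s),e(t))$, up to a unit constant and conjugation. By (5.2) and (3.1), its mean has modulus at most $2|m(r)|+L^C\varepsilon\sqrt r$. The other factors are bounded by constants independent of $L$. The contribution is at most $Ch+L^C\varepsilon r_0^{3/2}$.

Altogether, each coefficient is at most
$$Ch+L^C\big(h^{3/2}+h/r_0+\varepsilon r_0^{3/2}\big).$$
Choose first $C_2$ large and then $\delta$ small. The bound becomes $C'h$, which proves (6.1). ∎

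### 6.3. Proof of Proposition 2.1

Clearly $\mathbb P(\mathcal G(0))\ge\frac12$. Suppose that $\mathbb P(\mathcal G(t_0))\ge\frac12$. Proposition 6.1, Markov's inequality and a union bound over a time grid show that $\|J(t,0)\|\le L$ on $[0,t_1]$ w.o.p. Together with Lemma 4.4, this shows that $\mathcal G(t_1)$ holds w.o.p.

Each step uses only the lower bound $\frac12$, and its constants are independent of $t_0$. So no loss accumulates, and induction reaches $t_*$.

The bound on $\mathsf K_j$ follows from (4.1) and Lemma 3.2(b). The bound on $O(t)$ follows from Proposition 5.1, (4.5) and (3.1). ∎

## 7. Comparison of ensembles

In this section, $\partial$ denotes differentiation in the real or imaginary part of an entry of $H$, with $g$ fixed. The notation $\partial^k$ allows different entries. When all derivatives concern the entry $(a,b)$, we write $\operatorname{av}$ for the root mean square over $a<b$. Put $\varsigma=\sqrt{T/d}$. Exponents of $L$ may depend on $k$, which will be bounded in terms of $\beta$ and $q$.

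### 7.1. Derivative bounds

**Lemma 7.1.** *On $\{\Theta\le2L^{2p}\}$, for $\mathsf T\in\mathcal T$, $k\ge1$, and unit vectors $y,y'$ independent of $(a,b)$,*
$$\|\partial^k\mathsf T\|\lessapprox T^k,\qquad\operatorname{av}\|\partial^k\mathsf T\,y\|+\operatorname{av}\|\partial^k\mathsf T^\top y'\|\lessapprox\varsigma T^k.$$

*Proof.* The matrix $\Delta=\partial H$ is supported on the entries $(a,b)$ and $(b,a)$. Hence $\operatorname{av}\|\Delta y\|\lesssim d^{-1/2}\|y\|$, which treats $\mathsf T=H$.

**Functions of $H$.** Expand $\partial^kU(s)$ by Duhamel's formula. For $|s|\le L$, the bound on the entries of $U(s)g$ gives $\|\partial^kU(s)g\|\lessapprox1$. Applying the averaged bound to the outermost $\Delta$ shows that the component along any fixed unit vector has $\operatorname{av}\lessapprox d^{-1/2}$.

By Fourier inversion the same holds for $\partial^kA(H)g$, since the region $|s|>L$ is negligible. Similarly, $\|\partial^k\varphi(H)\|\lesssim1$ and $\operatorname{av}\|\partial^k\varphi(H)y\|\lesssim d^{-1/2}\|y\|$.

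**The forced equation.** Define
$$\|x\|_*=\sup_t\|x(t)\|+\max_j\|x_j\|_{L^2},\qquad\|f\|_\dagger=\inf_{f=f'+f''}\Big(\int\|f'\|\,dt+\sum_j\|f_j''\|_{L^2}\Big).$$
We claim that solutions of (2.2), forwards or backwards from a time $s_0$, satisfy
$$\|u\|_*\lessapprox\|u(s_0)\|+\|f\|_\dagger.\tag{7.1}$$
For the initial value and for $f'$, this follows from the bounds on $J$ and $\mathsf K_j$ and Minkowski's inequality.

For a force at the single site $j$, duality and (2.3) give $\|\int_IJ(s,0)^{-1}if\,ds\|\lessapprox\|f_j\|_{L^2(I)}$. Decompose the triangle $\{s<t\}$ dyadically, down to unit length. At each of the $O(\ell)$ scales, apply this bound and the bound on the $\mathsf K_j$, and sum the squares. The remaining diagonal strip is bounded directly. This proves (7.1).

**The solution.** The derivative $\partial^kv$ solves (2.2). Its force is a sum of terms
$$\Delta\,\partial^{k-1}v,\qquad \varepsilon B(\partial^{k_1}v,\partial^{k_2}v,\partial^{k_3}v),\quad k_1+k_2+k_3=k,\quad k_i<k.$$
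Since $\|v_j\|_{L^2}\lessapprox\sqrt T$ and $\varepsilon t_*\lesssim\sqrt T$, induction and (7.1) give the first of the bounds
$$\|\partial^kv\|_*\lessapprox T^{k-1/2},\qquad\operatorname{av}\Big|\sum_j\bar y_j\,\partial^kv_j(t)\Big|\lessapprox\varsigma\, T^{k-1/2}\|y\|.\tag{7.2}$$
For the second, pair the force with the adjoint solution $y(s)$, which does not depend on $(a,b)$. In the term containing $\Delta$, use
$$\operatorname{av}\big(\|y_a\|_{L^2}+\|y_b\|_{L^2}\big)\lesssim\varsigma\sup_s\|y(s)\|.$$
In a nonlinear term, at least two factors are differentiated. For one of them use the induction hypothesis and
$$\operatorname{av}\|y\odot\partial^{k_1}v\|\le\|y\|\max_j\operatorname{av}|\partial^{k_1}v_j|,$$
and for the others use the first bound. Mean-field terms carry a factor $d^{-1/2}$ without averaging. This proves (7.2), and treats $v_j(t)$.

The bounds for $O(t)$ follow from the product rule. A term with a derivative on $v$ carries a factor $d^{-1/2}$, and the remaining term is covered by the bounds on $\partial^k\varphi(H)$.

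**The propagator.** Let $\mathcal L=H+3\varepsilon B(v,v,\cdot)$. The same estimates give, for a path $y$ independent of $(a,b)$ in the second inequality,
$$\|\partial^k\mathcal L\,y\|_\dagger\lessapprox T^k\|y\|_*,\qquad\operatorname{av}\|\partial^k\mathcal L\,y\|_\dagger\lessapprox\varsigma T^k\|y\|_*.$$
Now $\partial^kJ(\cdot,0)y$ is a sum of iterated Duhamel integrals with factors $\partial^{k_i}\mathcal L$, where $k_i\ge1$ and $\sum k_i=k$. Use (7.1) at each step, and the averaged bound for the factor that acts first.

Since $\mathcal L$ is symmetric, the transposed expressions have the same form with time reversed. They start from a homogeneous solution for $J^\top$, and from a solution forced at site $j$ for $\mathsf K_j^\top$. Neither depends on $(a,b)$. This treats $J$ and $\mathsf K_j$. ∎

**Corollary 7.2.** *For all Hermitian $H$, all $g$, and $k\ge1$,*
$$|\partial^kF|\lessapprox T^k,\qquad\operatorname{av}|\partial^kF|\lessapprox\varsigma T^k.$$

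*Proof.* We may assume $\Theta\le2L^{2p}$. The derivatives of $\mathcal B=\mathsf T^\top\mathsf T$ satisfy the bounds of Lemma 7.1. The quantity $\partial^k\operatorname{tr}\mathcal B^p$ is a sum of terms
$$\operatorname{tr}(\mathcal B^{p_1}D_1\cdots\mathcal B^{p_n}D_n),\qquad D_i=\partial^{k_i}\mathcal B,\quad k_i\ge1,\quad\sum p_i=p-n.$$
Let $b_\alpha,y_\alpha$ be the eigenvalues and unit eigenvectors of $\mathcal B$. Expand each power, and sort according to the position carrying the largest eigenvalue, as in Section 6.2. The other powers become contractions, so the trace is bounded by
$$\sum_i\sum_\alpha b_\alpha^{p-n}\,\|D_iy_\alpha\|\prod_{j\ne i}\|D_j\|.$$
We have $\sum_\alpha b_\alpha^{p-n}\le\operatorname{tr}\mathcal B^p+2d$. Summing over $\mathcal T$ proves both bounds for $L^{-2p}\Theta$. The chain rule gives them for $F$. ∎

### 7.2. Odd derivatives

Call a derivative $\partial^k$ *odd* if some index occurs an odd number of times among the endpoints of its $k$ entries. Let $\mathfrak m_k$ be the supremum of $|\mathbb E\,\partial^kF|$ over odd derivatives, and over all ensembles with independent centered entries obeying our moment bounds. No variance condition is imposed here.

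**Lemma 7.3.** *If $T\le d^{1/9}$, then $\mathfrak m_3\lessapprox d^{-3/2}T^8+d^{-1}$.*

*Proof.* Let $G=\partial^kF$, and suppose that the index $b$ occurs an odd number of times. Let $D$ be the diagonal matrix that changes the sign of coordinate $b$. Since $F(DHD,Dg)=F(H,g)$, and $Dg$ has the law of $g$,
$$2\,\mathbb EG(H,g)=\mathbb EG(H,g)-\mathbb EG(DHD,g).$$
Change the signs of the entries $(b,c)$, $c\neq b$, one at a time. At each step, expand to fourth order around the matrix with that entry set to zero.

The even orders cancel, and the first order vanishes by centering. The third order is $O(d^{-3/2})$ times expectations of third derivatives of $G$ in the entry $(b,c)$. The remainder is $\lessapprox d^{-5/2}T^{k+5}$.

For all but at most $2k$ values of $c$, this index occurs exactly three times in the new derivative, which is therefore odd. For the other values we use Corollary 7.2. Hence
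$$\mathfrak m_k\lessapprox d^{-1/2}\mathfrak m_{k+3}+d^{-3/2}T^{k+5}.$$
Iterate eight times, using $d^{-1/2}T^3\le d^{-1/6}$ and finally $\mathfrak m_{27}\lessapprox T^{27}$. ∎

### 7.3. Proof of Proposition 2.2

For $\theta\in[0,1]$, let each entry of $H^\theta$ independently have the Wigner law with probability $\theta$, and the GUE law otherwise. Then $\frac d{d\theta}\mathbb EF(H^\theta,g)$ is a sum over $a\le b$. Each term is the difference between the expectations obtained by replacing the entry $(a,b)$ with a fresh Wigner entry and with a fresh GUE entry.

Expand both around $H^\theta$, with a remainder of large fixed order $K$. By Corollary 7.2, the total remainder is $\lessapprox d^{2-K/2}T^K$. This is at most $N^{-1}$ for large $K$ and small $\delta$, since $T\le N^{1/3}$.

The terms of order $k\le q$ cancel because the moments match. For $k>q$, the coefficient is bounded by
$$C d^{-k/2}\big(1+\sqrt d\,|H^\theta_{ab}|\big)^k.$$
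The diagonal entries therefore contribute $\lessapprox d^{1-k/2}T^k$. By Cauchy–Schwarz and Corollary 7.2, the off-diagonal entries contribute
$$\lessapprox d^{2-k/2}\varsigma\, T^k=d^{(3-k)/2}\,T^{k+1/2}.$$
For $k\ge\max\{q+1,4\}$, both bounds are negative powers of $N$, because $2-4\beta<\vartheta_q$.

Only $q=2$, $k=3$ remains. The diagonal contribution is $\lessapprox d^{-1/2}T^3$. Off the diagonal, the coefficients are deterministic differences of third moments, and the derivatives are odd. By Lemma 7.3, their contribution is
$$\lesssim d^{1/2}\mathfrak m_3\lessapprox d^{-1}T^8+d^{-1/2}.$$
These too are negative powers of $N$. Taking $\delta$ small and integrating in $\theta$ completes the proof. ∎

## References

[1] M. Bayati, M. Lelarge, A. Montanari. Universality in polytope phase transitions and message passing algorithms. *Ann. Appl. Probab.* 25 (2015).

[2] F. Benaych-Georges, A. Knowles. Lectures on the local semicircle law for Wigner matrices. arXiv:1601.04055.

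[3] A. Black, R. Drogin, F. Hernández. Tail bounds for the Dyson series of random Schrödinger equations. arXiv:2502.02566.

[4] T. Buckmaster, P. Germain, Z. Hani, J. Shatah. Onset of the wave turbulence description of the longtime behavior of the nonlinear Schrödinger equation. *Invent. Math.* 225 (2021).

[5] M. Christ, A. Kiselev. Maximal functions associated to filtrations. *J. Funct. Anal.* 179 (2001).

[6] B. Collins, A. Guionnet, E. Maurel-Segala. Asymptotics of unitary and orthogonal matrix integrals. *Adv. Math.* 222 (2009).

[7] C. Collot, P. Germain. On the derivation of the homogeneous kinetic wave equation. *Comm. Pure Appl. Math.* 78 (2025).

[8] A. Dembo, R. Gheissari. Diffusions interacting through a random matrix: universality via stochastic Taylor expansion. arXiv:2006.13167.

[9] Y. Deng, Z. Hani. Full derivation of the wave kinetic equation. *Invent. Math.* 233 (2023).

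[10] Y. Deng, Z. Hani. Long time justification of wave turbulence theory. arXiv:2311.10082.

[11] G. Dubach, P. Germain, B. Harrop-Griffiths. On the derivation of the homogeneous kinetic wave equation for a nonlinear random matrix model. *Ars Inven. Anal.* (2023), Paper No. 7.

[12] K. M. Frahm, D. L. Shepelyansky. Nonlinear perturbation of random matrix theory. *Phys. Rev. Lett.* 131 (2023), 077201.

[13] M. Hadac, S. Herr, H. Koch. Well-posedness and scattering for the KP-II equation in a critical space. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 26 (2009).

[14] A. Knowles, J. Yin. Anisotropic local laws for random matrices. *Probab. Theory Related Fields* 169 (2017).

[15] E. H. Lieb, W. Thirring. Inequalities for the moments of the eigenvalues of the Schrödinger Hamiltonian and their relation to Sobolev inequalities. In *Studies in Mathematical Physics*, Princeton University Press, 1976.

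[16] J. Lukkarinen, H. Spohn. Weakly nonlinear Schrödinger equation with random initial data. *Invent. Math.* 183 (2011).

[17] E. S. Meckes, M. W. Meckes. Spectral measures of powers of random matrices. *Electron. Commun. Probab.* 18 (2013), no. 78.

[18] T. Tao, V. Vu. Random matrices: universality of local eigenvalue statistics. *Acta Math.* 206 (2011).
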